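\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=28mm,vmargin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\bX}{\overline{\mathsf X}}
\newcommand{\bY}{\overline{\mathsf Y}}
\newcommand{\bZ}{\overline{\mathsf Z}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
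\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\arabic*)},leftmargin=*}
\title[Period images and automorphic cohomology]{A Lefschetz theorem for period images and algebraicity of automorphic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a compact arithmetic quotient of the non-classical domain
$\SU(2,q)/\mathrm S(\mathrm U(1)\times\mathrm U(q)\times\mathrm U(1))$,
and let $L$ be its Hodge line. The manifold $X$ is not algebraic.
For $q\ge5$ and $m>2q$, we prove that its automorphic cohomology
$H^1(X,L^m)$ is the inverse limit of the coherent cohomology groups
of the projective period images formed by its horizontal Shimura
subvarieties.

As an application, for large $m$ we obtain a canonical structure over
$\Qb$ on automorphic cohomology for all the groups $\SU(2,q)$ and
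$\Sp(1,r)$. The latter groups have no Shimura variety. We also show
that the semiampleness of the Griffiths line is not uniform: no fixed
power is globally generated on all period images in $X$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We work over $\C$. Let $D$ be a Mumford--Tate domain, let $\Gamma$ be a
torsion-free arithmetic group acting on it, and put $X=\Gamma\backslash D$.
The Hodge filtration defines a line bundle $L$ on $X$ which is positive
in the horizontal directions. For a Shimura variety, the sections of
$L^m$ are modular forms, and they have a canonical structure over $\Qb$.
If $D$ is non-classical, then $X$ is not algebraic \cite{GRT} and $L^m$
has no sections. Griffiths and Schmid \cite{GS} found that modular forms
are then replaced by a higher cohomology group $H^s(X,L^m)$, the
\emph{automorphic cohomology}. Griffiths' programme \cite{Gri} asks
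whether the period images $Y\subset X$ are algebraic, and how they are
related to automorphic cohomology.

The first question is now settled. Bakker--Brunebarbe--Tsimerman
\cite{BBT} proved that period images are quasi-projective.
Bakker--Filipazzi--Mauri--Tsimerman \cite{BFMT} proved semiampleness of
the extended Griffiths line, and Hu--Liu--Shen \cite{HLS} gave a proof
without o-minimality. These theorems produce sections on one period
image at a time. We address the second question. For a family of
non-classical domains, we show that the automorphic cohomology of $X$
can be recovered from the algebraic geometry of its period images.

Let $F\ne\Q$ be totally real and let $K/F$ be a CM extension. Let $(V,h)$
be a hermitian space over $K$ which has signature $(2,q)$ at one place
$v_0$, with $q\ge1$, and is negative definite at the other infinite
places. Put $V_\C=V\otimes_{K,v_0}\C$ and
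\[
 D=\{(x,y)\in\PP(V_\C)\times\PP(V_\C^\vee):
       y(x)=0,\ h|_x>0,\ h|_y>0\}.
\]
This domain parametrizes Hodge structures of weight two with
$H^{2,0}=x\oplus y$. Its Hodge line is $L=\det H^{2,0}=x\otimes y$, and
its Griffiths line is $L^2$. Let $\Gamma\subset\SU(V,h)$ be a congruence
subgroup which preserves an $\cO_K$-lattice $\Lambda\subset V$ and acts
trivially on $\Lambda/3\Lambda$. Then $X=\Gamma\backslash D$ is a compact
complex manifold of dimension $2q+1$. We say that it is of
\emph{unitary type}. For large $m$, the cohomology of $L^m$ lies in
degree one and has dimension of order $m^{2q+1}$ \cite{GS}.

Each $K$-subspace $A\subset V$ defines a horizontal submanifold
\[
 D_A=\{(x,y)\in D:x\subset A_\C,\ y(A)=0\},
\]
which is empty or a product of two balls. A \emph{special period image}
is a finite union $Y\subset X$ of images of such submanifolds. We give it
the seminormal structure. It is a projective variety, and the pair
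$(Y,L|_Y)$ has a canonical model over $\Qb$ by Lemma~\ref{lem:models}.

\begin{theorem}[Lefschetz theorem; Theorem~\ref{thm:lefschetz}]
\label{intro:lefschetz}
Let $X$ be of unitary type, with $q\ge5$, and let $m>2q$. Then
restriction is an isomorphism
\[
 H^1(X,L^m)\xrightarrow{\ \sim\ }\varprojlim_Y H^1(Y,L^m),
\]
where $Y$ runs over the special period images in $X$.
\end{theorem}

All the groups $H^1(Y,L^m)$ are finite-dimensional. Hence there are
projective varieties $Y\subset Y'$ with
\[
 H^1(X,L^m)\simeq\im\bigl(H^1(Y',L^m)\to H^1(Y,L^m)\bigr).
\]
The right side is defined by algebraic geometry over $\Qb$.

The first application also covers groups whose symmetric space has no
complex structure. Let $U$ be a hermitian space over a totally definite
quaternion algebra over $F$ containing $K$. Assume that it has signature
$(1,r)$ at $v_0$, with $r\ge1$, and is negative definite at the other
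infinite places. As a $K$-space, $U$ carries a hermitian form $h$ and a
symplectic form $\omega$. The group $\Sp(1,r)$ acts on the domain of
positive lines $x\subset U_\C$, whose Hodge line is $L=x^{\otimes2}$.
A quotient by a congruence subgroup as above is said to be of
\emph{symplectic type}. It is the twistor space of a compact quaternionic
hyperbolic manifold; for $r=1$ this is a real hyperbolic four-manifold.
Its special period images are formed from the balls of positive lines in
the $\omega$-isotropic $K$-subspaces of $U$.

\begin{theorem}[Algebraicity of automorphic cohomology;
Theorem~\ref{thm:rational}]\label{intro:rational}
Let $X$ be of unitary or symplectic type, and let $m$ be sufficiently
large in terms of $\dim X$. Then $H^1(X,L^m)$ has a unique
$\Qb$-structure for which the restriction to every special period image
is defined over $\Qb$. It is preserved by change of level and by Hecke
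operators.
\end{theorem}

Carayol \cite{Car98,Car05} raised the problem of an arithmetic structure
on automorphic cohomology. He studied $\SU(2,1)$ through Penrose
transforms of Picard modular forms and through expansions at the
boundary. Green--Griffiths--Kerr \cite{GGK} developed the first method
and studied values at CM points. These methods use a Shimura variety for
the same group, or a cusp; in the symplectic case above there is neither.
The representations involved are the quaternionic discrete series of
Gross and Wallach \cite{GW}. They also occur in Betti cohomology, so the
algebraicity of their Hecke eigenvalues was known. The new point is the
description of the automorphic cohomology itself as coherent cohomology
of algebraic varieties.

The second application concerns the exponent in the semiampleness
theorems of \cite{BFMT,HLS}.

\begin{corollary}[No uniform exponent; Corollary~\ref{cor:uniform}]
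\label{intro:uniform}
Let $X$ be of unitary type. For every $M>0$ there is a connected special
period image $Y\subset X$ on which none of $L,L^2,\ldots,L^M$ is globally
generated.
\end{corollary}

These period images are not claimed to be irreducible or normal. Thus
the corollary does not decide the effective b-semiampleness conjecture
\cite[Conjecture 7.13.3]{PS}. Our hypothesis on $m$ also excludes
Carayol's degenerate limits of discrete series.

The subvarieties in Theorem~\ref{intro:lefschetz} have dimension
$q<\frac12\dim X$, and the usual Lefschetz arguments do not apply.
A class in the inverse limit is described by a cocycle on a countable
dense set of CM points. The difficulty is that this cocycle need not
satisfy any bound or continuity condition. We order the CM points by
height. A descent, similar in spirit to the reduction of modular symbols
\cite{AR}, shows that the cocycle can be chosen to grow polynomially.
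Interpolation to high order then shows that squaring the height costs
only a constant factor. A bounded cocycle is close to a continuous one,
and a continuous one comes from $X$. The last step uses two ideas from
contact geometry: horizontal fillings in the higher Heisenberg groups
\cite{All}, and the first differential of Rumin's complex \cite{Rum}.
We prove the forms that we need. To pass to smaller groups, we use
Poincar\'e series, as in \cite{WW}.

Section~\ref{sec:prelim} fixes the conventions and proves three analytic
lemmas. Section~\ref{sec:sections} treats sections and proves
Corollary~\ref{intro:uniform}. Section~\ref{sec:lefschetz} proves the
Lefschetz theorem, and Section~\ref{sec:rational} constructs the rational
structures.

\section{Preliminaries}\label{sec:prelim}

Until Section~\ref{sec:rational}, the manifold $X$ is of unitary type and
$m>2q$. We put $n=q+2$ and $d=[K:\Q]$. Constants in $O(\cdot)$, $\ll$ and
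$\asymp$ may depend on $X$ and $m$.

\subsection{Special period images}

For a subspace $A$ of $V$ or $V^\vee$, we write $A^\perp$ for its
annihilator in the dual space, and $\B(A)$ for the set of positive lines
in $A_\C$. Thus $D_A=\B(A)\times\B(A^\perp)$ for $A\subset V$. If this set
is nonempty, we call $A$ and $A^\perp$ \emph{special}. Each of them then
has positive index one, so both factors are balls. The subgroup of
$\Gamma$ which acts trivially on $A^\perp$ acts cocompactly on $\B(A)$,
and conversely. For the stabilizer $\Gamma_A$ of $A$, the quotient
$S_A=\Gamma_A\backslash D_A$ is projective and finite over $X$.

The letters $a$ and $b$ denote $K$-lines in $V$ and $V^\vee$. A
\emph{node} is a point $(a,b)\in D$. Nodes are dense in every $D_A$. Each
node lies on two \emph{leaves},
\[
 \{a\}\times\B(a^\perp),\qquad \B(b^\perp)\times\{b\}.
\]
A \emph{plane} is a two-dimensional $K$-subspace. All our constructions
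are symmetric in $V$ and $V^\vee$.

\begin{lemma}\label{lem:models}
Every special period image $Y$ is projective, and $L|_Y$ is ample. The
pair $(Y,L|_Y)$ has a model over $\Qb$ which is compatible with
inclusions, change of level and translation by $\SU(V,h)$.
\end{lemma}
\begin{proof}
Let $S=\coprod S_{A_i}\to Y$ be the defining finite surjection. The line
$L$ is ample on $S$, hence on $Y$ \cite{Gra}. Each $S_{A_i}$ is a
connected Shimura variety, and $L$ is an automorphic line bundle on it.
We have
\begin{equation}\label{eq:intersection}
 D_A\cap D_{A'}=\B(A\cap A')\times\B((A+A')^\perp).
\end{equation}
Hence $(S\times_XS)_{\mathrm{red}}$ is covered by finitely many connected
Shimura varieties, and its two projections come from morphisms of Shimura
data. By the functoriality of canonical models of automorphic bundles
\cite[Chapter III]{Mil}, this relation and the identification of the two
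pullbacks of $L$ are defined over $\Qb$. Since $Y$ is seminormal, its
section ring consists of the sections on $S$ whose two pullbacks agree.
This subring is defined over $\Qb$, and its Proj is the required model.
The compatibilities follow from the same functoriality.
\end{proof}

A basis of $V_\C$ gives a chart on $D$:
\begin{equation}\label{eq:chart}
 x=[1:u:v],\qquad y=[t:w:-1],\qquad v=t+w\cdot u,\qquad u,w\in\C^q.
\end{equation}
We trivialize $L$ by these two vectors. The chart is \emph{rational} if
the basis is defined over $K$. In the coordinates $(u,w,t)$, put
\[
 \mathsf X_i=\partial_{u_i},\qquad
 \mathsf Y_i=\partial_{w_i}-u_i\partial_t,\qquad
 \mathsf Z=\partial_t,\qquad
 [\mathsf X_i,\mathsf Y_j]=-\delta_{ij}\mathsf Z.
\]
The flows of the $\mathsf X_i$ fix $y$, and those of the $\mathsf Y_i$
fix $x$.

\subsection{Heights}

A point $z\in D$ defines a Hodge norm on $V\otimes_\Q\R$. For a
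$K$-subspace $W$, put
$H_z(W)=\operatorname{covol}_z(W\cap\Lambda)^{1/d}$. We use the dual
lattice for subspaces of $V^\vee$. We fix a base point $o$ and write
$H=H_o$. The following facts from the geometry of numbers are standard;
see \cite{Sch,BV}.
\begin{enumerate}
\item We have $H(W)\gg1$, $H(W^\perp)\asymp H(W)$ and
$H(W+W')H(W\cap W')\ll H(W)H(W')$. There are $O(Q^{nd})$ lines with
$H\le Q$.
\item For $W'\subset W$, the lattice induced on $W/W'$ contains a
$K$-basis $e_1,\ldots,e_r$ whose lengths $\lambda_1\le\cdots\le\lambda_r$
satisfy $\prod\lambda_i\asymp H(W)/H(W')$. Its covering radius is
$O(\lambda_r)$, and the shortest dual vector has length
$\asymp1/\lambda_r$.
\end{enumerate}
In particular, a lattice vector $e\ne0$ in $V/a$ defines a plane
$\ell\supset a$ with $H(\ell)\ll H(a)\|e\|$. When we approximate a vector
of $V_\C$ by lattice vectors, its components at the other places are
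taken to be zero.

If $A\subset V$ is special, $H_z(A)$ is independent of $z\in D_A$, since
it is computed by the discriminant of $h$ on $A\cap\Lambda$. We denote it
by $\hgt(A)$, and put $\hgt(A^\perp)=\hgt(A)$. This height is
$\Gamma$-invariant, and $\hgt(A)\asymp H(A)$ whenever $D_A$ meets a fixed
compact set. A node has \emph{level $T$} if $\hgt(a),\hgt(b)\le T$. The
nodes of level $T$ form finitely many $\Gamma$-orbits.

\subsection{Approximately holomorphic sections}

We write $\Delta_\rho$ for the polydisc of radius $\rho$.

\begin{lemma}[Interpolation]\label{lem:interpolation}
Fix $\rho,\eta,k>0$. Let $E\subset\C^s$ be an affine subspace, let
$Z\subset E$ be $T^{-\eta}$-dense in $E\cap\Delta_{2\rho}$, and let
$z\in E\cap\Delta_\rho$. For large $T$, there are points $z_i\in Z$ within
$O(T^{-\eta})$ of $z$ and weights with $\sum|p_i|=O(1)$ such that
\[
 \Bigl|f(z)-\sum p_if(z_i)\Bigr|\ll T^{-k}\sup|f|
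\]
for every holomorphic function $f$ on $E\cap\Delta_{2\rho}$.
\end{lemma}
\begin{proof}
Fix a finite set which is unisolvent for polynomials of degree at most
$k/\eta$. Scale it by a large constant times $T^{-\eta}$, centre it at
$z$, and move its points into $Z$. The Lagrange weights for evaluation at
$z$ remain bounded. Taylor's formula gives the estimate.
\end{proof}

\begin{lemma}[Hyperplanes]\label{lem:hyperplanes}
Let $q\ge2$ and fix $\rho>0$. Let $\cF$ be a family of affine hyperplanes
in $\C^q$. For $E\in\cF$, let $f_E$ be holomorphic on
$E\cap\Delta_{4\rho}$, with $|f_E|\le S$. Let $\kappa>0$ be small. Assume
that, for all $E_1,E_2\in\cF$, the hyperplanes $E\in\cF$ with
\[
 |f_E-f_{E_j}|\le B\quad\text{on }E\cap E_j\cap\Delta_{3\rho}
 \qquad(j=1,2)
\]
are $\kappa$-dense among all hyperplanes meeting $\Delta_{2\rho}$. Then
there is a holomorphic function $f$ on $\Delta_\rho$, of size $O(B+S)$,
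with $|f-f_E|\ll B+\kappa S$ on $E\cap\Delta_\rho$ for every $E\in\cF$.
\end{lemma}
\begin{proof}
Put $\varepsilon=B+\kappa S$. Suppose that $z_j\in E_j$, $j=1,2$, lie
within $O(\kappa)$ of $z\in\Delta_{2\rho}$. We choose $E$ as in the
hypothesis, passing within $O(\kappa)$ of $z$ at a definite angle to both
$E_j$. Cauchy's estimate gives
$f_{E_1}(z_1)-f_{E_2}(z_2)=O(\varepsilon)$. We define a piecewise constant
function $g$ on $\Delta_{2\rho}$ by choosing one such value on each cube
of side $\kappa$.

Every coordinate disc lies within $O(\kappa)$ of a member of $\cF$. On
that disc, $g$ is therefore within $O(\varepsilon)$ of a holomorphic
function. Let $C_i$ be the Cauchy integral over $|z_i|=3\rho/2$. Then
$g-C_ig=O(\varepsilon)$ for $|z_i|\le\rho$, and we take
$f=C_1\cdots C_qg$.
\end{proof}

On a ball $\B$ of dimension at most $q$, a \emph{section} will mean a
section of the $m$th power of the tautological line, with its invariant
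norm. The kernel of the Bergman projection $P$ has norm proportional to
$\cosh^{-m}(\dist)$. It is integrable because $m>2q$. Hence $P$ is an
equivariant bounded projection from bounded sections onto bounded
holomorphic sections.

\begin{lemma}[Gluing]\label{lem:gluing}
Let $\Gamma_0$ be a torsion-free discrete group of unitary automorphisms
of $\B$ and its tautological line, and fix $\rho>0$. For each $z\in\B$,
let $\varphi_z$ be a holomorphic section on the metric ball $B(z,\rho)$.
Assume that they are uniformly bounded, and that they and their
$\Gamma_0$-translates agree up to $\varepsilon$ on overlaps. Then there is
a $\Gamma_0$-invariant holomorphic section $\varphi$ with
$|\varphi-\varphi_z|\ll\varepsilon$ for every $z$. The constant does not
depend on $\Gamma_0$.
\end{lemma}
\begin{proof}
We put $g(z)=\varphi_z(z)$ on a Borel fundamental domain and extend
invariantly. Using only countably many of the $\varphi_z$, we may take $g$
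to be Borel. The section $g'=g-Pg$ is within $\varepsilon$ of a
holomorphic section on every ball of radius $\rho$. A partition of unity
and the interior estimate for $\bar\partial$ show that it is within
$O_R(\varepsilon)$ of a holomorphic section on every ball of radius $R$.

Let $P_R$ be the truncation of the kernel of $P$ at distance $R$,
normalized to reproduce holomorphic sections. We fix $R$ with
$\|P-P_R\|\le\frac12$. Since $Pg'=0$,
\[
 \|g'\|_\infty\le\|g'-P_Rg'\|_\infty+\tfrac12\|g'\|_\infty.
\]
The first term on the right is $O(\varepsilon)$, so $\varphi=Pg$ has the
required property.
\end{proof}

\section{Sections on special period images}\label{sec:sections}

\subsection{Points of small height}

Points of small height can avoid large regions of a special ball. They
nevertheless control bounded holomorphic sections.

\begin{lemma}[Sampling]\label{lem:sampling}
For every $R\ge1$ there is a constant $C_R$ with the following property.
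Let $T\ge C_R$, and let $W$ be special, with $\dim W\ge2$ and
$\hgt(W)\le RT$. Every bounded holomorphic section $f$ on $\B(W)$
satisfies
\[
 \sup|f|\le C_R\sup\{|f(a)|:a\in\B(W)\text{ rational},\ \hgt(a)\le T\}.
\]
\end{lemma}
\begin{proof}
Otherwise there is a sequence of triples $(T,W,f)$ with $T\to\infty$ and
$\sup|f|=1$, for which the supremum on the right tends to zero. After
translation by $\Gamma$, we have $|f(x)|\ge\frac12$ for a point
$(x,y)\in D_W$ in a fixed compact set. On a subsequence, $W_\C$ tends to a
nondegenerate subspace $W_\infty$ of positive index one, and $f$ tends to
a nonzero holomorphic section $f_\infty$ on $\B(W_\infty)$.

The lattice $W\cap\Lambda$ has covering radius $O(T)$, and it contains a
vector $e_1$ of length $O(T^{1/2})$. We may assume that the complex line
of $e_1$ tends to $\C e$. Given a vector $v_*\in W_\infty$, choose
$v_T\in W\cap\Lambda$ within $O(T)$ of $Tv_*$. On a subsequence, the
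$v_0$-component of $v_T/T$ tends to a vector $v$ with $v-v_*=O(1)$. Its
other components are bounded. The lines $\C v$ obtained in this way are
dense in $\PP(W_\infty)$.

Take such a $v$ which is positive and is not proportional to $e$. The
space $\C v+\C e$ has signature $(1,1)$. Hence
\[
 \Omega=\{\xi\in\C:0<h(v+\xi e)<\varepsilon\}
\]
is open and nonempty for every $\varepsilon>0$. For $\xi\in\Omega$, we add
to $v_T$ an element of $\cO_Ke_1$ within $o(T)$ of $T\xi e$. The resulting
lines $a$ tend to $\C(v+\xi e)$, and $\hgt(a)\ll\varepsilon^{1/d}T$. For
small $\varepsilon$, it follows that $f_\infty$ vanishes on an open subset
of the disc $\B(\C v+\C e)$, hence at $\C v$. Thus $f_\infty=0$, a
contradiction.
\end{proof}

Put $\delta=1/(40nd)$. Let $T$ be large, and let $J$ be $T^\delta$ or
$T^{2\delta}$. A line is \emph{low} if $H\le J$. There are $O(T^{1/20})$
low lines. A subspace is \emph{clean} if it contains no low line, and a
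line $a$ is \emph{generic} if $a^\perp$ is clean. By Minkowski's theorem,
a generic line is not low. In what follows, \emph{dense in $W$} means
$T^{-\eta}$-dense in $\PP(W_\C)$, with $\eta=\delta/50$.

\begin{lemma}[Density]\label{lem:density}
Let $W$ be a $K$-subspace of dimension $r\ge2$.
\begin{enumerate}
\item Let $Q\ge T^{1/2}$, and let $W^\perp$ be clean. Assume that
$H(W)\le Q^{1/2}$, or that $W$ is clean and $H(W)\le QJ^{r-11/10}$. Then
the generic lines with $H\le Q$ are dense in $W$.
\item Let $Q\ge T$, $H(W)\ll Q$ and $W'\subsetneq W$. Given
$O(T^{1/20})$ proper subspaces of $W/W'$, the lattice vectors of length at
most $Q^2$ which avoid them have directions dense in $W/W'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) In both cases $\lambda_r\ll QJ^{-1/10}$ and
$\lambda_{r-1}\ll Q^{2/3}$. Given a unit vector $x\in W_\C$, choose a
lattice vector $v$ within $O(\lambda_r)$ of $QJ^{-1/20}x$, with nonzero
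$e_r$-coordinate. No low covector vanishes on $W$. Each therefore
restricts to a nonzero affine function of $(k_i)$ on the vectors
$v+\sum_{i<r}k_ie_i$. The product of these functions is nonzero for some
integers $k_i=O(T^{1/20})$. The corresponding line is generic, has
$H\le Q$, and makes an angle $O(J^{-1/20})$ with $x$.

(2) The successive minima of $W/W'$ are $O(Q)$. We approximate a vector of
length $Q^2/2$ and add $\sum k_ie_i$, with integers $k_i=O(T^{1/20})$
chosen to avoid the given subspaces.
\end{proof}

\subsection{Extension of sections}

Fix a chart \eqref{eq:chart} centred at a point $z\in D$. A \emph{local
family at $z$}, indexed by sets of lines $\cA$ and $\cB$, consists of
holomorphic functions $\varphi_a(w)$ and $\psi_b(u)$ on $\Delta_\rho$, of
size $T^{O(1)}$. Here $a\in\cA$ and $b\in\cB$ run over the lines whose
coordinates are smaller than $\rho$. We view these functions as sections
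on the leaves, and write $\varphi_a(b)$ and $\psi_b(a)$ for their values
at a node. The radius $\rho$ and all constants are independent of $T$. We
allow $\rho$ to be decreased a bounded number of times.

\begin{lemma}\label{lem:unique}
Consider a local family indexed by all lines with $H\le T^8$. Assume that
$\varphi_a(b)+\psi_b(a)=O(1)$ at the nodes, and that $\varphi_a,\psi_b$
are $O(1)$ for the generic lines with $H\le T^{1/2}$. Then they are $O(1)$
for all lines with $H\le T^3$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:interpolation}, $\varphi_a=O(1)$ as soon as the lines
$b$ with $\psi_b=O(1)$ are dense in $a^\perp$. The same holds with the
two sides exchanged. We apply Lemma~\ref{lem:density}(1) to $W=a^\perp$.
It passes the bound from generic lines with $H\le Q$ to generic lines with
$H\le QJ^{1/2}$. After a bounded number of steps we reach $T^8$. The same
lemma then gives the bound for the lines with $J<H\le T^3$. By
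Lemma~\ref{lem:density}(2), these are dense in the annihilator of each low
line.
\end{proof}

\begin{proposition}\label{prop:extension}
Let $\mathcal T$ be a holomorphic $L^m$-torsor on $X$. Every compatible
system of sections of $\mathcal T$ on the special period images extends to
a holomorphic section on $X$. In particular,
\[
 \varprojlim H^0(Y,L^m)=0,\qquad
 H^1(X,L^m)\hookrightarrow\varprojlim H^1(Y,L^m).
\]
\end{proposition}
\begin{proof}
Let $s$ be the given system and let $\sigma$ be a smooth section of
$\mathcal T$ on $X$. Let $S(T)-1$ be the supremum of $|s-\sigma|$ on the
leaves with $\hgt\le T$. Locally on $X$, the section $\sigma$ is within
$O(1)$ of a holomorphic section. By Lemma~\ref{lem:gluing}, $s-\sigma$ is
therefore within $O(1)$ of a bounded holomorphic section on each leaf.
Lemma~\ref{lem:sampling} gives
\begin{equation}\label{eq:section-growth}
 S(2T)\ll1+\max\{|s-\sigma|(z):z\text{ a node of level }T\}\le S(T).
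\end{equation}
Hence $S(T^9)\le T^{O(1)}S(T)$. We subtract a local holomorphic section
of $\mathcal T$ from $s$, divide by $S(T)$, and apply
Lemma~\ref{lem:unique}, with opposite signs on the two families of
leaves. Since $X$ is compact, we obtain $S(T^2)\ll S(T)$.

Consider nodes $(a,b)$ and $(a',b')$ of level $T$ at distance at most $r$
in a rational chart, where $1/T\le r\le1$. We view $a$ as the point
$(u,v)$ and $b$ as the affine function $u\mapsto t+w\cdot u$. Choose a
rational point $p$ on the graph of $b$, at distance $\asymp\sqrt r$ from
both $a$ and $a'$. There is a rational affine function $b''$ whose graph
contains $p$ and $a'$, with $b''-b=O(\sqrt r)$. We obtain a path along
leaves,
\begin{equation}\label{eq:path}
 (a,b),\quad(p,b),\quad(p,b''),\quad(a',b''),\quad(a',b'),
\end{equation}
of diameter $O(\sqrt r)$ and level $T^{O(1)}$. By Cauchy's estimate on
these leaves, the values of $s-\sigma$ at its ends differ by
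$O(\sqrt r\,S(T))$.

Suppose that $S(T)\to\infty$. Then $(s-\sigma)/S(T)$ tends to zero at each
fixed node. By the estimate just proved, it tends to zero uniformly on the
nodes of level $T$. This contradicts \eqref{eq:section-growth}. Hence
$S(T)$ is bounded, and $s$ extends continuously from the nodes to $X$. The
extension is holomorphic on a dense set of leaves of each family. It is
killed by $\bX_i$ and $\bY_i$ as a distribution, hence also by $\bZ$. It
is therefore holomorphic.

The manifold $X$ is covered by rational curves on which $L$ has degree
$-2$, so $H^0(X,L^m)=0$. Finally, suppose that $\mathcal T$ is trivial on
every $Y$. Its spaces of sections form an inverse system of nonempty
finite-dimensional affine spaces. The inverse limit is nonempty, so
$\mathcal T$ is trivial.
\end{proof}

\begin{corollary}\label{cor:uniform}
Let $Y_0\ne\varnothing$ be a connected special period image and let $M>0$.
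There is a connected special period image $Y\supset Y_0$ such that every
section of $L^j$ on $Y$, for $1\le j\le M$, vanishes on $Y_0$.
\end{corollary}
\begin{proof}
Take $m=(2q+1)M!$. An inverse system of finite-dimensional spaces
satisfies the Mittag-Leffler condition. By
Proposition~\ref{prop:extension}, the map
$H^0(Y,L^m)\to H^0(Y_0,L^m)$ is therefore zero for some $Y$. We keep the
connected component containing $Y_0$ and raise sections of $L^j$ to the
power $m/j$.
\end{proof}

The same conclusion holds for $Y$ with its reduced structure in $X$, since
its sections pull back to the seminormalization.

\section{The Lefschetz theorem}\label{sec:lefschetz}

In this section $q\ge5$.

\subsection{Torsors and cocycles}

A class in $\varprojlim H^1(Y,L^m)$ is represented by compatible
$L^m$-torsors on a cofinal sequence of special period images. Kodaira
vanishing gives $H^1(S_A,L^m)=0$, because $m>q+1$. Hence the torsor has a
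$\Gamma_A$-invariant holomorphic section $\tau_A$ on every $D_A$.

A \emph{gauge} is a $\Gamma$-equivariant choice of such sections
$\tau_a$ and $\tau_b$ on the leaves. Its \emph{cocycle} is
\[
 c(a,b)=\tau_a(a,b)-\tau_b(a,b),\qquad
 N(T)=\max\{|c(z)|:z\text{ a node of level }T\}.
\]
A change of gauge replaces $c(a,b)$ by $c(a,b)-\varphi_a(b)-\psi_b(a)$,
where $\varphi_a$ and $\psi_b$ are equivariant families of holomorphic
sections on the leaves. The constants below do not depend on the torsor or
the gauge.

The products of balls impose the following relation on $c$.

\begin{lemma}[Exchange]\label{lem:exchange}
Let $\ell\subset V$ be a special plane with $\hgt(\ell)\le RT$ and
$T\ge C_R$. Let $\mu=\sum p_i\ev_{a_i}$ be a finite combination of
evaluations at rational points of $\B(\ell)$. Let $\|\mu\|$ be its norm on
bounded holomorphic sections. There is a bounded holomorphic section $f$
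on $\B(\ell^\perp)$ such that, for every rational $b\in\B(\ell^\perp)$,
\[
 \Bigl|\sum p_ic(a_i,b)-f(b)\Bigr|
 \le C_R\|\mu\|\sup\{|c(a',b)|:a'\subset\ell,\ \hgt(a')\le T\}.
\]
\end{lemma}
\begin{proof}
On $D_\ell$ we have $c(a,b)=f_a(b)+g_b(a)$, where
$f_a=\tau_a-\tau_\ell$ and $g_b=\tau_\ell-\tau_b$. Each $f_a$ is a bounded
holomorphic section on $\B(\ell^\perp)$. All the $g_b$ lie in one
finite-dimensional space $\mathcal M$ of modular forms on $\B(\ell)$. By
Lemma~\ref{lem:sampling} and duality, $\mu$ agrees on $\mathcal M$ with a
combination $\sum p'_j\ev_{a'_j}$, where $\hgt(a'_j)\le T$ and
$\sum|p'_j|\le C_R\|\mu\|$. We take
$f=\sum p_if_{a_i}-\sum p'_jf_{a'_j}$. The difference to be estimated is
then $\sum p'_jc(a'_j,b)$.
\end{proof}

\subsection{Polynomial growth}

\begin{proposition}\label{prop:growth}
There is a constant $C$ with the following property. For large $T$, any
gauge can be changed on the leaves with $\hgt>T$ so that
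\[
 N(2^jT)\le C^jN(T)\qquad\text{for all }j\ge0.
\]
\end{proposition}
\begin{proof}
It suffices to treat $j=1$ by changing the leaves with $T<\hgt\le2T$. Put
$N=N(T)$, and fix a positive line $a$ with $T<\hgt(a)\le2T$.

\emph{Step 1. Hyperplanes in the leaf.}
Let $R$ be a large constant. Let $\cF$ be the set of special planes
$\ell\supset a$ with $\hgt(\ell)\le RT$. Each gives a hyperplane
$\B(\ell^\perp)$ of $\B(a^\perp)$. We may translate any given point of the
leaf into a fixed compact set. The lattice of $V/a$ then has covering
radius $O(1)$. Hence these hyperplanes are $\kappa$-dense among all
hyperplanes near that point, with $\kappa\ll1/R$.

Moreover, every rational $b\in\B(a^\perp)$ with $\hgt(b)\le2T$ lies on one
of them. Indeed, after translating $(a,b)$ into the compact set, the
lattice of $b^\perp/a$ has covolume $O(1)$. It therefore contains a
nonzero vector of length $O(1)$.

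\emph{Step 2. Sections on the hyperplanes.}
Lemma~\ref{lem:exchange}, with $\mu=\ev_a$, gives sections $f_\ell$ with
\begin{equation}\label{eq:hyperplane-section}
 c(a,b)-f_\ell(b)=O_R(N)\qquad(b\subset\ell^\perp,\ \hgt(b)\le T).
\end{equation}
By Lemma~\ref{lem:sampling}, $S=\sup_\ell\|f_\ell\|_\infty$ is finite.
Suppose that two distinct hyperplanes meet. Then
$\hgt(\ell+\ell')\ll R^2T$, and $(\ell+\ell')^\perp$ has dimension at
least two. Lemma~\ref{lem:sampling} and \eqref{eq:hyperplane-section}
give $f_\ell-f_{\ell'}=O_R(N)$ on the intersection. For the same reason,
$f_{\gamma\ell}-\gamma f_\ell=O_R(N)$ for $\gamma\in\Gamma_a$.

\emph{Step 3. Change of gauge.}
By Lemmas~\ref{lem:hyperplanes} and~\ref{lem:gluing}, there is a
$\Gamma_a$-invariant holomorphic section $\varphi$ on the leaf with
\[
 |f_\ell-\varphi|\le O_R(N)+C'\kappa S\qquad(\ell\in\cF).
\]
Here $C'$ does not depend on $R$. We fix $R$ so that $C'\kappa\le\frac12$.
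We subtract $\varphi$ from $\tau_a$ and from all the $f_\ell$, and repeat.
After finitely many repetitions, $S=O(N)$. If $N=0$, the corrections
converge and give $S=0$. By Step~1 and \eqref{eq:hyperplane-section}, we
now have $c(a,b)=O(N)$ for $\hgt(b)\le T$. We do this for one line $a$ in
each $\Gamma$-orbit.

The cocycle is now $O(N)$ for $\hgt(a)\le2T$ and $\hgt(b)\le T$. We repeat
the argument for the lines $b$ with $T<\hgt(b)\le2T$. This time
Lemma~\ref{lem:exchange} gives the analogue of
\eqref{eq:hyperplane-section} for all $a$ with $\hgt(a)\le2T$. Hence
$N(2T)=O(N)$.
\end{proof}

\subsection{Powers of the height}

\begin{proposition}\label{prop:power}
For each $k\ge1$ there is a constant $C(k)$ with the following property.
If $T\ge C(k)$ and a gauge satisfies $N(T)\le1$, then some gauge satisfies
$N(T^k)\le C(k)$.
\end{proposition}
\begin{proof}
It suffices to take $k=2$. By Proposition~\ref{prop:growth}, we may assume
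that $N(Q)\le Q^{O(1)}$ for $Q\ge T$. All subspaces in this proof have
$H\le T^{O(1)}$. We take $J=T^\delta$ and fix $z\in D$. We say that a pair
of sets $(\cA,\cB)$ is \emph{controlled} if there is a local family at $z$
with
\[
 c(a,b)-\varphi_a(b)-\psi_b(a)=O(1)
 \qquad(a\in\cA,\ b\in\cB,\ b(a)=0).
\]

\emph{Step 1. Enlarging a controlled pair.}
Let $(\cA,\cB)$ be controlled, and let $\cB'\subset\cB$. Suppose that a
line $a\notin\cA$ has a nonempty family $\cF$ of planes through it, with
the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The set $\cA$ is dense in every $\ell\in\cF$.
\item For $\ell_1,\ell_2\in\cF$, consider the planes $\ell\in\cF$ such
that $\cB$ is dense in $(\ell+\ell_1)^\perp$ and in $(\ell+\ell_2)^\perp$.
Their directions are dense in $V/a$.
\item Every $b\in\cB'$ with $b(a)=0$ vanishes on some $\ell\in\cF$.
\end{enumerate}
We claim that $a$ can be added to $(\cA,\cB')$, with uniform constants and
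without changing the existing functions.

For $\ell\in\cF$, Lemma~\ref{lem:interpolation} and (i) give points
$a_i\in\cA$ on $\ell$ and bounded weights $p_i$. We may require the norm
of $\mu=\ev_a-\sum p_i\ev_{a_i}$ to be smaller than any prescribed power
of $1/T$. Lemma~\ref{lem:exchange} gives a section $f$, which has size
$T^{O(1)}$ by Lemma~\ref{lem:sampling}. For $b\in\cB$ in $\ell^\perp$, we
obtain
\[
 \begin{aligned}
 c(a,b)&=f(b)+\sum p_ic(a_i,b)+O(1)\\
       &=f(b)+\sum p_i\varphi_{a_i}(b)+\psi_b(a)+O(1).
 \end{aligned}
\]
The second equality interpolates $\psi_b$. Put
$f_\ell=f+\sum p_i\varphi_{a_i}$. For the planes in (ii),
$f_\ell-f_{\ell_j}$ is $O(1)$ at the points of $\cB$. By
Lemma~\ref{lem:interpolation}, it is $O(1)$ on the whole intersection in a
smaller polydisc. We apply Lemma~\ref{lem:hyperplanes} with
$\kappa\ll T^{-\eta}$, subtract the resulting function, and repeat. A
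bounded number of repetitions gives $\varphi_a$ with
$\varphi_a-f_\ell=O(1)$ for all $\ell\in\cF$. The claim follows from
(iii).

\emph{Step 2. Generic lines.}
Let $\cA_Q$ and $\cB_Q$ be the sets of generic lines with $H\le Q$. For
$Q=T^{2/3}$, this pair is controlled by the zero functions. Suppose that
it is controlled for some $Q\ge T^{2/3}$, and put $Q'=QJ^{1/20}$. For
$a\in\cA_{Q'}\setminus\cA_Q$, let
\[
 \cF=\{\ell\supset a:\ell\text{ clean},\ H(\ell)\le H(a)J^{17/20}\}.
\]
The annihilator of every subspace containing $a$ is clean. Thus
Lemma~\ref{lem:density}(1) gives (i). If $b\in\cB_{Q'}$ vanishes on $a$,
Minkowski's theorem in $b^\perp/a$ gives a plane
$a\subset\ell\subset b^\perp$ with $H(\ell)\ll H(a)J^{1/20}$. It is clean
because $b$ is generic. This proves (iii).

For (ii), it suffices to find planes $\ell\ne\ell_j$ with $\ell+\ell_j$
clean. Indeed, $(\ell+\ell_j)^\perp$ has dimension at least four and
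$H\ll QJ^{7/4}$, so Lemma~\ref{lem:density}(1) applies to it. Since $a$ is
generic, the lattice of $V/a$ contains a $K$-basis $e_i$ of length
$O(1/J)$. Given a direction, choose a lattice vector $e_0$ of length
$\asymp J^{33/40}$ approximating it. Consider
\[
 e=e_0+\sum k_ie_i,\qquad k_i\in\cO_K,\quad\|k_i\|\le J^{9/5}.
\]
These vectors lie within an angle $O(J^{-1/40})$ of the given direction,
and their planes satisfy the required height bound. We must avoid
$\ell_j/a$ and the subspaces $(\ell_j+a')/a$ with $a'$ low. Each has
codimension at least $n-3$ in $V/a$. The proportion of excluded vectors is
therefore
\[
 O\bigl(J^{nd}\,J^{-9(n-3)d/5}\bigr)=o(1),
\]
because $n\ge7$. This proves (ii). The same count, with $a$ in place of
$\ell_j$, shows that $\cF$ is nonempty.

By Step~1, $(\cA_{Q'},\cB_Q)$ is controlled. Exchanging the two sides, we
find that $(\cA_{Q'},\cB_{Q'})$ is controlled. A bounded number of these
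steps reaches any fixed power of $T$.

\emph{Step 3. Arbitrary lines.}
Put $Q_1=T^9$ and $Q_{i+1}=Q_i^{20}$. We start from
$(\cA_{Q_4},\cB_{Q_4})$ and apply Step~1 three times.

First we add all $a$ with $J<H(a)\le Q_3$, and keep $\cB'=\cB_{Q_3}$. Let
$\cF$ consist of the planes through $a$ with $H\le Q_3^4$ for which both
$\ell$ and $\ell^\perp$ are clean. Lemma~\ref{lem:density}(1) gives (i).
For (ii), we use Lemma~\ref{lem:density}(2) in $V/a$ to avoid the
subspaces in Step~2 and the kernels of the low lines in $a^\perp$; we then
use Lemma~\ref{lem:density}(1) as before. For (iii), we avoid the same
kernels in $b^\perp/a$. They are proper subspaces because $b$ is not low.
The resulting plane is clean because $b$ is generic.

Next we add all $b$ with $H(b)\le Q_2$, and keep the lines $a$ with
$J<H(a)\le Q_2$. We use the planes $\ell\supset b$ with $H\le Q_2^4$ and
$\ell^\perp$ clean. Lemma~\ref{lem:density}(1) gives (i). By
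Lemma~\ref{lem:density}(2), these planes have dense directions, and the
lines with $J<H\le Q_3$ are dense in every $(\ell+\ell_j)^\perp$. This
gives (ii). For (iii), we avoid in $a^\perp/b$ the kernels of the low
lines in $b^\perp$, using that $a$ is not low.

Finally we add all $a$ with $H(a)\le Q_1$, and keep the lines $b$ with
$H(b)\le Q_1$. We use all planes through $a$ with $H\le Q_1^4$. The three
conditions follow from Lemma~\ref{lem:density}(2).

Thus all lines with $H\le T^9$ are controlled at $z$. The functions of the
generic lines with $H\le T^{2/3}$ are still zero.

\emph{Step 4. The global gauge.}
We choose finitely many points $z$ whose final neighbourhoods have
$\Gamma$-translates covering $D$. Only finitely many translations occur on
overlaps. Consider the difference of two of the translated local families.
It satisfies the hypotheses of Lemma~\ref{lem:unique} with
$J=T^{2\delta}$. Indeed, a line with $H\le T^{1/2}$ which is generic for
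this value of $J$ has zero function in both families. Hence, on slightly
smaller neighbourhoods, the families agree up to $O(1)$ for the leaves
with $\hgt\le T^2$. Lemma~\ref{lem:gluing} replaces them by equivariant
holomorphic sections on these leaves, with error $O(1)$. The resulting
gauge has $N(T^2)=O(1)$.
\end{proof}

\subsection{Limits of bounded cocycles}

\begin{proposition}\label{prop:limit}
There is an integer $k$ with the following property. Consider a sequence
of torsors with gauges, and numbers $T\to\infty$, such that $N(T^k)$ is
bounded. After passing to a subsequence and changing the gauges, there is
a holomorphic $L^m$-torsor on $X$, with a cocycle $c_0$, such that
\[
 \max\{|c(z)-c_0(z)|:z\text{ a node of level }T\}\longrightarrow0.
\]
\end{proposition}
\begin{proof}
Every subspace used below is obtained from nodes of level $T^5$ by a
bounded number of rational operations with parameters of height
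$T^{O(1)}$. We choose $k$ so large that all of them have $\hgt\le T^k$.

\emph{Step 1. Small loops.}
We work in a relatively compact part of a rational chart, with
$1/T\le r\le1$. Suppose that $a\ne a'$ are within $r$ of each other and
span a special plane $\ell$. Apply Lemma~\ref{lem:exchange} to
$\mu=\ev_a-\ev_{a'}$. It gives
\begin{equation}\label{eq:nearby}
 c(a,b)-c(a',b)=f(b)+O(r)\qquad(b\subset\ell^\perp),
\end{equation}
where $f$ is holomorphic. It is $O(1)$ by Lemma~\ref{lem:sampling}. In
particular, if $b,b'\subset\ell^\perp$ are within $r$ of each other, then
\begin{equation}\label{eq:square}
 c(a,b)-c(a',b)-c(a,b')+c(a',b')=O(r).
\end{equation}

For a path of nodes along leaves, add up the increments of $c$ over the
steps in which $a$ is fixed. We call the result its \emph{transport}. We
claim that a loop with a bounded number of steps and diameter at most $r$
has transport $O(\sqrt r)$.

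View the loop as a cycle of points $a_i$ and affine functions $b_i$, where
the graph of $b_i$ contains $a_i$ and $a_{i+1}$. Choose a rational point
$p$ on the graph of $b_1$, at distance $\asymp\sqrt r$ from $a_1$. Since
$q\ge2$, we can require $u(p)-u(a_1)$ to make a definite angle with every
complex line $\C(u(a_{i+1})-u(a_i))$. The graph of $b_i$ misses $p$ by
$O(r)$. Hence there is a rational affine function $b'_i=b_i+O(\sqrt r)$
whose graph contains $a_i$, $a_{i+1}$ and $p$. By \eqref{eq:square}, up to
errors $O(\sqrt r)$,
\[
 \begin{aligned}
 c(a_i,b_i)-c(a_{i+1},b_i)
 &=c(a_i,b'_i)-c(a_{i+1},b'_i)\\
 &=\bigl(c(a_i,b'_i)-c(p,b'_i)\bigr)
   -\bigl(c(a_{i+1},b'_{i+1})-c(p,b'_{i+1})\bigr).
 \end{aligned}
\]
The sum over $i$ telescopes, which proves the claim.

\emph{Step 2. Splitting the cocycle.}
For nodes $z,z'$ of level $T^5$, let $\theta(z,z')$ be the transport along
a path \eqref{eq:path}. If $z,z',z''$ are within $r$ of one another,
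Step~1 gives
\[
 \theta(z,z')+\theta(z',z'')-\theta(z,z'')=O(r^{1/4}).
\]
Let $r_j=\varepsilon^j$, for a small constant $\varepsilon$. Choose a
maximal $r_j$-separated set of these nodes. On the set of all these nodes,
take a partition of unity $\chi_\zeta$ indexed by it, with supports of
radius $2r_j$ and Lipschitz constants $O(1/r_j)$. Starting from $g_0=0$,
we define
\[
 g_{j+1}(z)=\sum_\zeta\chi_\zeta(z)\bigl(g_j(\zeta)+\theta(\zeta,z)\bigr).
\]
Let $d_j$ be the maximum of $|g_j(z')-g_j(z)-\theta(z,z')|$ over pairs at
distance at most $8r_j$. The terms in the sum differ by at most
$d_j+O(r_j^{1/4})$. The weights vary by $O(\varepsilon)$ over a distance
$8r_{j+1}$. Hence
\[
 d_{j+1}\ll\varepsilon d_j+r_j^{1/4},\qquad|g_{j+1}-g_j|\le d_j.
\]
For small $\varepsilon$, it follows that $d_j\ll r_j^{1/4}$. We stop at
$r_j\asymp1/T$ and obtain a bounded function $g$ with
$g(z')-g(z)=\theta(z,z')+O(r^{1/4})$ at distance at most $r$.

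By Step~1, $\theta(z,z')$ agrees up to $O(r^{1/4})$ with the transport of
a single step when $z$ and $z'$ lie on one leaf. Put $c''=g$ and $c'=c-g$.
Then
\begin{equation}\label{eq:splitting}
 c=c'+c''.
\end{equation}
Over a distance $r\ge1/T$, the function $c'$ varies by $O(r^{1/4})$ when
$a$ is fixed, and $c''$ varies by $O(r^{1/4})$ when $b$ is fixed. A
partition of unity on $X$ gives a bounded $\Gamma$-invariant decomposition
with the same properties on all nodes of level $T^5$.

If $\hgt(a)\le T$, these nodes are $1/T$-dense in the leaf of $a$. We
extend $c'(a,\cdot)$ to an invariant Borel section $c'_a$ on the leaf by
using a nearby node. We subtract $Pc'_a$ from $\tau_a$, and do the same on
the other side. Thus we may assume that $Pc'_a=0$ and $Pc''_b=0$ on the
leaves with $\hgt\le T$.

\emph{Step 3. Continuity.}
Let $a$ and $a'$ vary with $T$, have $\hgt\le T$, and tend to the same
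positive line $x$. On a subsequence, $c'_a$ and $c'_{a'}$ converge locally
uniformly to bounded continuous sections on $\B(x^\perp)$. We claim that
the limits are equal.

Fix a hyperplane of $\B(x^\perp)$, given by a complex plane
$\ell_\infty\supset x$. The lines with $\hgt\le T$ are $T^{-1/2}$-dense
near $x$. We can therefore choose such lines $a''\to x$ for which both
$a+a''$ and $a'+a''$ tend to $\ell_\infty$. Nodes of level $T^5$ become
dense in the corresponding hyperplanes. By \eqref{eq:nearby} and
\eqref{eq:splitting}, every limit of $c'_a-c'_{a''}$ or of
$c'_{a'}-c'_{a''}$ is holomorphic on $\B(\ell_\infty^\perp)$. Thus the
limit of $c'_a-c'_{a'}$ is holomorphic on every hyperplane, hence
holomorphic. It is killed by $P$, by dominated convergence, so it is zero.

It follows that $c'(z)-c'(z')\to0$ whenever two nodes of level $T$ tend to
the same point. The same holds for $c''$. By the Arzel\`a--Ascoli
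argument, a subsequence of the cocycles converges, uniformly on the nodes
of level $T$, to a continuous section $c_0$ of $L^m$ on $X$.

\emph{Step 4. The differential equations.}
Fix a special subspace $A\subset V$. On its nodes,
$c(a,b)=f_a(b)+g_b(a)$, where $f_a$ and $g_b$ lie in fixed
finite-dimensional spaces of modular forms. Let $I'$ and $I''$ be
projections onto these spaces, given by interpolation at finitely many
rational points. Then $(1-I')(1-I'')c=0$. This identity passes to $c_0$
and extends to $D_A$ by continuity. Hence $c_0|_{D_A}$ is the sum of a
continuous section holomorphic in $x$ and one holomorphic in $y$. Thus
$\bar\partial_x\bar\partial_yc_0=0$ on $D_A$. By density, this holds for
complex subspaces $A$ as well.

If $\sum\xi_i\xi'_i=0$, the flows of $\sum\xi_i\mathsf X_i$ and
$\sum\xi'_i\mathsf Y_i$ commute. Each joint orbit is a product of two
curves in some such $D_A$. The corresponding mixed derivative of $c_0$
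therefore vanishes. Consequently, for some distribution $\beta$,
\[
 \bX_i\bY_jc_0=\delta_{ij}\beta.
\]
We define a $(0,1)$-current by $\alpha(\bX_i)=0$,
$\alpha(\bY_i)=\bY_ic_0$ and $\alpha(\bZ)=-\beta$. For $j\ne i$,
\[
 \bX_i\beta=\bX_j\bX_i\bY_jc_0=0,\qquad
 \bY_i\beta=\bX_j\bY_j\bY_ic_0=-\bZ\,\bY_ic_0.
\]
These identities say that $\bar\partial\alpha=0$. By the Dolbeault lemma,
there is locally a distribution $s$ with
\begin{equation}\label{eq:local-sections}
 \bX_is=0,\qquad\bY_i(s-c_0)=0\qquad(1\le i\le q).
\end{equation}

\emph{Step 5. The torsor.}
We check that $s$ is continuous. Let $M_{\mathsf X}$ and $M_{\mathsf Y}$
average over the flows of $\sum\xi_i\mathsf X_i$ and
$\sum\xi_i\mathsf Y_i$. We use a smooth probability density which is
radial in each $\xi_i$ and is supported in a product of small annuli. The
mean value property gives $M_{\mathsf X}s=s$ and
$s-M_{\mathsf Y}s=c_0-M_{\mathsf Y}c_0$. Hence
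$s-M_{\mathsf Y}M_{\mathsf X}M_{\mathsf Y}s$ is continuous. The three
flows, with parameters $\xi,\xi',\xi''$, send $(u,w,t)$ to
\[
 \bigl(u+\xi',\ w+\xi+\xi'',\ t-\xi\cdot u-\xi''\cdot(u+\xi')\bigr).
\]
This is a submersion in the parameters when $\xi'\ne0$. Thus
$M_{\mathsf Y}M_{\mathsf X}M_{\mathsf Y}$ has a smooth kernel, and $s$ is
continuous.

Two solutions of \eqref{eq:local-sections} differ by a holomorphic
section. The solutions therefore form a holomorphic $L^m$-torsor on $X$,
identified continuously with $L^m$. For this torsor, $c_0$ is a
holomorphic section on the leaves with $a$ fixed, and $0$ is a holomorphic
section on the leaves with $b$ fixed. This gauge has cocycle $c_0$.
\end{proof}

\subsection{The comparison theorem}

\begin{theorem}[Lefschetz theorem]\label{thm:lefschetz}
If $q\ge5$ and $m>2q$, then $H^1(X,L^m)\to\varprojlim H^1(Y,L^m)$ is an
isomorphism.
\end{theorem}
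\begin{proof}
Injectivity is Proposition~\ref{prop:extension}. Fix a class in the
inverse limit. Let $\mathrm d(T)$ be the infimum of $N(T)$ over all
gauges, after subtracting any class from $H^1(X,L^m)$. This is the
distance to a linear subspace of a finite-dimensional space, so it is
attained.

Suppose that $\mathrm d(T)>0$ for a sequence $T\to\infty$. We subtract a
minimizing class and divide by $\mathrm d(T)$. The resulting torsors have
distance one at level $T$, and have gauges with $N(T)=1$. By
Proposition~\ref{prop:power}, they have gauges with $N(T^k)$ bounded.
Proposition~\ref{prop:limit} then shows that their distances tend to zero
on a subsequence. This is a contradiction.

Hence $\mathrm d(T)=0$ for some large $T$. After subtracting a class from
$X$, Proposition~\ref{prop:growth} gives a gauge with $c=0$ at every node.
We obtain a section $s$ on the nodes which is holomorphic along every
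leaf. On the nodes of $D_A$, the difference $s-\tau_A$ lies in a fixed
finite-dimensional space of modular forms in each variable separately. It
therefore lies in the tensor product of these spaces. Thus $s$ extends
holomorphically to $D_A$. Nodes are dense in the intersections
\eqref{eq:intersection}, so the extensions agree there, and they are
$\Gamma$-equivariant. They trivialize the torsor on every seminormal $Y$.
\end{proof}

\section{Rational structures}\label{sec:rational}

Let $X'=\Gamma'\backslash D'$ be of unitary or symplectic type, with group
$G'$ and underlying $K$-hermitian space $U$. We add a negative definite
space to obtain $V\supset U$ with $q\ge5$, and put $G=\SU(V,h)$. We use a
lattice in $V$ which has the given lattice of $U$ as an orthogonal
summand. There is an equivariant embedding $j:D'\to D$ with $j^*L=L$. In
the symplectic case it is $x\mapsto(x,\omega(x,\cdot))$.

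In that case, an isotropic $W\subset U$ containing a positive vector is
special in $V$, and $j(\B(W))\subset D_W$. In both cases, $j$ maps special
subvarieties into special subvarieties by morphisms of Shimura data. The
proof of Lemma~\ref{lem:models} applies to $X'$, and the induced maps of
special period images are defined over $\Qb$.

\subsection{Injectivity}

\begin{lemma}\label{lem:injective}
For $m>2q$, the map $H^1(X',L^m)\to\varprojlim H^1(Y',L^m)$ is injective.
\end{lemma}
\begin{proof}
The unitary case is Proposition~\ref{prop:extension}. In the symplectic
case we follow its proof, with the discs $\B(W)$ of isotropic planes in
place of the leaves. Let $s$ be a compatible system of sections of a
torsor, and let $\sigma$ be a smooth section. Let $S(T)-1$ be the maximum
of $|s-\sigma|$ at the rational points with $\hgt\le T$. By
Lemmas~\ref{lem:gluing} and~\ref{lem:sampling}, applied in weight $2m$, we
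have $|s-\sigma|\ll S(T)$ on the discs with $\hgt(W)\ll T$.

We identify $U$ with $U^\vee$ by $\omega$. The lattice of $a^\perp/a$ has
covolume $\asymp1$. Hence each $a$ lies on an isotropic plane $W$ with
$H(W)\ll H(a)$. This gives $S(2T)\ll S(T)$.

We next use Lemma~\ref{lem:density} in $U$, and interpolate along discs by
Lemma~\ref{lem:interpolation}. If $a$ is generic, then
$W\subset W^\perp\subset a^\perp$ are clean. The bound $O(S(T))$ therefore
passes from generic points with $H\le Q$ to those with $H\le QJ^{1/2}$.
It reaches the generic points with $H\le T^{20}$ in a bounded number of
steps. If $J<H(a)\le T^3$, Lemma~\ref{lem:density}(2) in $a^\perp/a$ gives
an isotropic plane $W\supset a$ with $W^\perp$ clean and $H(W)\ll T^9$.
Those generic points are dense in $W$, so the bound holds at $a$. Finally,
the points with $J<H\le T^3$ are dense in an isotropic plane through each
low point. Hence $S(T^2)\ll S(T)$.

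In a rational affine chart, the isotropic lines of $\PP(U_\C)$ are the
horizontal lines of a Heisenberg group. Two rational points with
$\hgt\le T$ at distance at most $r$, where $r\ge1/T$, are joined by one
horizontal segment and one commutator of horizontal segments. These can be
chosen rational, with lengths $O(\sqrt r)$ and heights $T^{O(1)}$. We use
this path in place of \eqref{eq:path}. As in
Proposition~\ref{prop:extension}, $S(T)$ is bounded and $s$ extends
continuously. The extension is holomorphic along all horizontal lines,
hence holomorphic.
\end{proof}

\subsection{Restriction from a larger group}

We use the following facts for both $G$ and $G'$; see \cite[\S5]{GW} and
\cite{Wong}. We write $G_\R$ for the real group at $v_0$, and $\mathbf K$
for a maximal compact subgroup. The fibres of $D\to G_\R/\mathbf K$ are
rational curves on which $L$ has degree $-2$. Let
\[
 E:H^1(D,L^m)\longrightarrow\mathcal W=H^1(\PP^1,\cO(-2m))
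\]
be the restriction to the base fibre. For large $m$, the
$\mathbf K$-finite vectors of $H^1(D,L^m)$ form a discrete series module
$\pi$. The $\mathbf K$-type $\mathcal W$ occurs once in it, and $E$ is the
projection onto this type. The space $H^1(D,L^m)$ is the maximal
globalization
\[
 \Hom_{\mathfrak g,\mathbf K}\bigl(\pi^\vee,C^\infty(G_\R)\bigr).
\]
A class $\alpha$ is thus determined by the function
$f_\alpha(g)=E(g^{-1}\alpha)$. For large $m$, the $\mathbf K$-finite
matrix coefficients are integrable \cite{HS}. Since $H^0(D,L^m)=0$, we
have $H^1(\Gamma\backslash D,L^m)=H^1(D,L^m)^\Gamma$.

\begin{lemma}\label{lem:restriction}
For $m$ sufficiently large in terms of $\dim X'$, there is a congruence
subgroup $\Gamma\supset\Gamma'$ of $G$, trivial modulo $3$, such that
$j^*:H^1(\Gamma\backslash D,L^m)\to H^1(X',L^m)$ is surjective.
\end{lemma}
\begin{proof}
The map $j$ identifies the base fibres of $D'$ and $D$. Hence
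$f_{j^*\alpha}=f_\alpha|_{G'_\R}$. Let $i:\mathcal W\to\pi$ be the
equivariant splitting of $E$. By multiplicity one, $i'=j^*i$ is the
corresponding splitting for $G'$.

For $g\in G'_\R$ and $w\in\mathcal W$, integrability makes the Poincar\'e
series
\[
 \alpha'(g,w)=\sum_{\gamma\in\Gamma'}\gamma g\,i'(w)
\]
converge in the maximal globalization. These classes span $H^1(X',L^m)$.
Indeed, let $\beta$ be a class on $X'$. We unfold the inner product of
$f_\beta$ with $f_{\alpha'(g,w)}$ on $\Gamma'\backslash G'_\R$, and
project onto the type $\mathcal W$. By multiplicity one, the result is a
fixed positive multiple of $\langle f_\beta(g),w\rangle$. If all these
products vanish, then $\beta=0$.

Let $\Gamma_\nu=\Gamma'\cdot\Gamma(\nu!)$ for $\nu\ge3$, where
$\Gamma(\nu!)$ is the principal congruence subgroup of $G$. These groups
decrease. Their intersection is $\Gamma'$, because $G'$ is Zariski closed
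and $\Gamma'$ is a congruence subgroup. By absolute convergence,
\[
 j^*\sum_{\gamma\in\Gamma_\nu}\gamma g\,i(w)\longrightarrow\alpha'(g,w)
 \qquad(\nu\to\infty).
\]
We apply this to finitely many pairs $(g,w)$ giving a basis of
$H^1(X',L^m)$. For large $\nu$, the restricted classes also form a basis.
\end{proof}

\begin{theorem}[Algebraicity of automorphic cohomology]
\label{thm:rational}
Let $X'$ be of unitary or symplectic type, and let $m$ be sufficiently
large in terms of $\dim X'$. There is a unique $\Qb$-structure on
$H^1(X',L^m)$ for which every restriction map to a special period image is
defined over $\Qb$. It is preserved by change of level and by Hecke
operators.
\end{theorem}
\begin{proof}
Choose $X=\Gamma\backslash D$ by Lemma~\ref{lem:restriction}. Let
$Y'\subset X'$ be a special period image, and let $Y\subset X$ be one
containing $j(Y')$. By Theorem~\ref{thm:lefschetz} and the Mittag-Leffler
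condition, the image of $H^1(X,L^m)$ in $H^1(Y,L^m)$ is the image of
$H^1(Y_1,L^m)$ for some $Y_1\supset Y$. It is therefore defined over
$\Qb$, and so is its pullback to $Y'$. By Lemma~\ref{lem:restriction},
this pullback is the image of $H^1(X',L^m)$.

For large $Y'$, Lemma~\ref{lem:injective} identifies $H^1(X',L^m)$ with
that image. This gives the $\Qb$-structure and its uniqueness. It is
independent of $Y'$ because the inclusions are defined over $\Qb$.
Pullback under a change of level and translation by $G'(F)$ are defined
over $\Qb$ on special period images, so they preserve the structure. After
pullback to a smaller level, a Hecke operator is a finite sum of such
translations. It therefore preserves the structure as well.
\end{proof}

\begin{thebibliography}{BFMT}

\bibitem[All]{All} D.~Allcock, \emph{An isoperimetric inequality for the
Heisenberg groups}, Geom. Funct. Anal. \textbf{8} (1998), 219--233.

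\bibitem[AR]{AR} A.~Ash and L.~Rudolph, \emph{The modular symbol and
continued fractions in higher dimensions}, Invent. Math. \textbf{55}
(1979), 241--250.

\bibitem[BBT]{BBT} B.~Bakker, Y.~Brunebarbe and J.~Tsimerman,
\emph{o-minimal GAGA and a conjecture of Griffiths}, Invent. Math.
\textbf{232} (2023), 163--228.

\bibitem[BFMT]{BFMT} B.~Bakker, S.~Filipazzi, M.~Mauri and J.~Tsimerman,
\emph{Baily--Borel compactifications of period images and the
b-semiampleness conjecture}, arXiv:2508.19215.

\bibitem[BV]{BV} E.~Bombieri and J.~Vaaler, \emph{On Siegel's lemma},
Invent. Math. \textbf{73} (1983), 11--32.

\bibitem[Car98]{Car98} H.~Carayol, \emph{Limites d\'eg\'en\'er\'ees de
s\'eries discr\`etes, formes automorphes et vari\'et\'es de
Griffiths--Schmid: le cas du groupe $U(2,1)$}, Compositio Math.
\textbf{111} (1998), 51--88.

\bibitem[Car05]{Car05} H.~Carayol, \emph{Cohomologie automorphe et
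compactifications partielles de certaines vari\'et\'es de
Griffiths--Schmid}, Compos. Math. \textbf{141} (2005), 1081--1102.

\bibitem[Gra]{Gra} H.~Grauert, \emph{\"Uber Modifikationen und
exzeptionelle analytische Mengen}, Math. Ann. \textbf{146} (1962),
331--368.

\bibitem[GGK]{GGK} M.~Green, P.~Griffiths and M.~Kerr, \emph{Special
values of automorphic cohomology classes}, Mem. Amer. Math. Soc.
\textbf{231} (2014), no.~1088.

\bibitem[Gri]{Gri} P.~Griffiths, \emph{Periods of integrals on algebraic
manifolds: summary of main results and discussion of open problems},
Bull. Amer. Math. Soc. \textbf{76} (1970), 228--296.

\bibitem[GRT]{GRT} P.~Griffiths, C.~Robles and D.~Toledo, \emph{Quotients
of non-classical flag domains are not algebraic}, Algebr. Geom.
\textbf{1} (2014), 1--13.

\bibitem[GS]{GS} P.~Griffiths and W.~Schmid, \emph{Locally homogeneous
complex manifolds}, Acta Math. \textbf{123} (1969), 253--302.

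\bibitem[GW]{GW} B.~Gross and N.~Wallach, \emph{On quaternionic discrete
series representations, and their continuations}, J. Reine Angew. Math.
\textbf{481} (1996), 73--123.

\bibitem[HS]{HS} H.~Hecht and W.~Schmid, \emph{On integrable
representations of a semisimple Lie group}, Math. Ann. \textbf{220}
(1976), 147--149.

\bibitem[HLS]{HLS} Z.~Hu, K.~Liu and Y.~Shen, \emph{Semiampleness of Hodge
line bundles and b-semiampleness of the moduli part}, arXiv:2611.12744.

\bibitem[Mil]{Mil} J.~S. Milne, \emph{Canonical models of (mixed) Shimura
varieties and automorphic vector bundles}, in: Automorphic forms, Shimura
varieties, and $L$-functions, Vol.~I, Academic Press, 1990, 283--414.

\bibitem[PS]{PS} Yu.~Prokhorov and V.~Shokurov, \emph{Towards the second
main theorem on complements}, J. Algebraic Geom. \textbf{18} (2009),
151--199.

\bibitem[Rum]{Rum} M.~Rumin, \emph{Formes diff\'erentielles sur les
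vari\'et\'es de contact}, J. Differential Geom. \textbf{39} (1994),
281--330.

\bibitem[Sch]{Sch} W.~M. Schmidt, \emph{On heights of algebraic subspaces
and diophantine approximations}, Ann. of Math. (2) \textbf{85} (1967),
430--472.

\bibitem[WW]{WW} R.~O. Wells, Jr. and J.~A. Wolf, \emph{Poincar\'e series
and automorphic cohomology on flag domains}, Ann. of Math. (2)
\textbf{105} (1977), 397--448.

\bibitem[Won]{Wong} H.-W. Wong, \emph{Dolbeault cohomological realization
of Zuckerman modules associated with finite rank representations},
J. Funct. Anal. \textbf{129} (1995), 428--454.

\end{thebibliography}
\end{document}
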